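\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Remark}{Remark}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Example}{Example}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\sys}{\mathrm{sys}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tM}{\widetilde M}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\qed}{\hfill$\square$\medskip}

\title{Typical periodic optimization for geodesic flows in nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the minimization of ergodic averages for the geodesic flow of a closed manifold of nonpositive curvature. Such a flow need not be uniformly hyperbolic, and the known proofs that optimal orbits are typically periodic do not apply. We prove that, on every smooth closed surface of nonpositive curvature, an open dense set of H\"older or Lipschitz functions has a unique minimizing measure, carried by a closed geodesic. The same property is generic among $C^1$ functions. We also show that the result fails in every dimension $n\ge3$, and that in rank one the singular set is the only obstruction.
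\end{abstract}

\section{Introduction}

Uniform hyperbolicity is the standard hypothesis under which the problem
\begin{equation}\label{beta}
\beta(f)\doteq\min_{\mu\in\mathcal M}\int f\,d\mu,
\end{equation}
where $\mathcal M$ is the set of invariant probability measures of a dynamical system, is solved for most $f$ by a periodic orbit. This phenomenon is called {\it typical periodic optimization}, TPO. It was observed by Hunt and Ott \cite{HO} and conjectured by Yuan and Hunt \cite{YH}. Contreras \cite{C} proved it for expanding maps, and Huang, Lian, Ma, Xu and Zhang \cite{HL1}, \cite{HL2} proved it for Axiom A diffeomorphisms and for Axiom A attractors of flows. In particular, TPO holds for the geodesic flow $g^t$ on the unit tangent bundle $SM$ of a closed manifold of negative curvature. The proofs rest on shadowing and on the {\it Ma\~n\'e lemma}, which provides a H\"older {\it sub-action}, that is, a solution $u$ of
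\begin{equation}\label{sub}
u(g^tv)-u(v)\le\int_0^t\big[f(g^sv)-\beta(f)\big]\,ds\qquad\forall v\in SM,\ \forall t\ge0.
\end{equation}

When the curvature is only nonpositive, the {\it singular set}
\begin{equation}\label{sing}
\Sing\doteq\{v\in SM:\ \text{the geodesic of $v$ carries a parallel normal Jacobi field $\ne0$}\}
\end{equation}
may be nonempty, and hyperbolicity is lost on it. In its general form, the TPO conjecture concerns chaotic systems well beyond the uniformly hyperbolic ones (see \cite{J2} and the introduction of \cite{HJ1}). Geodesic flows in nonpositive curvature are the classical model of nonuniform hyperbolicity, but to our knowledge the question has remained open for all those which are not Anosov.

In this paper we settle it. We prove that TPO holds on {\it every} smooth closed surface of nonpositive curvature (Theorem \ref{main}), with no assumption on the set where the curvature vanishes. We also prove that it fails for some rank one manifold in each dimension $n\ge3$ (Theorem \ref{fail}).

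In more detail, we regard (\ref{beta}) as an optimal control problem in which the orbit may jump, at a price. If no minimizing measure lives on $\Sing$, a long stay near $\Sing$ is too expensive. This turnpike-type property makes the value function finite and H\"older continuous, and gives the Ma\~n\'e lemma in any dimension. We are thus left with a nonnegative, vanishing Lagrangian, which we penalize by the distance from a suitable closed geodesic. To handle the other functions, we show that on a nonflat surface every ergodic measure on $\Sing$ is periodic.

Outside uniform hyperbolicity, TPO is known for expanding Thurston maps \cite{LZ}, for typical nonuniformly expanding unimodal maps \cite{GG} and for large classes of subshifts \cite{HJ1}. It fails for other subshifts \cite{HJ1}, \cite{HJ2}. The reduction to the Markov boundary in \cite{HJ1} is a symbolic counterpart of our Corollary \ref{reduce}. For rank one geodesic flows, Liu, Wang and Wu \cite{LWW} bound the entropy of the optimizing measures of generic {\it continuous} functions, while sub-actions are constructed in \cite{LRR} for some expansive non-Anosov examples. As to the singular set of a surface, Wu \cite{W} proved that it consists of closed orbits if the region of negative curvature has finitely many components. F.~and J.~Rodriguez Hertz and Wu \cite{RRW} have recently proved that the Liouville measure is ergodic without this hypothesis. This alone does not exclude nonperiodic measures on $\Sing$, so we give a proof of the fact that we need.

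Several of our tools come from earlier work. The lower bound on the cost adapts the closing and distortion estimates of Burns, Climenhaga, Fisher and Thompson \cite{BCFT}. Pseudo-orbits with priced jumps are used to build sub-actions by Bousch \cite{Bo}, and a turnpike-type bound is used to obtain the continuity of a value function by Motta and Sartori \cite[Theorem 4.1]{MS}. Section \ref{approx} follows the scheme of \cite{HL1}, \cite{HL2} and uses a counting argument of Bressaud and Quas \cite{BQ}. The widening of a flat strip by strips that cross it is due to Cao and Xavier (see \cite{CS2}).

Section \ref{results} contains the main theorem and its reduction to the later results. In Section \ref{subactions} we construct sub-actions, and in Section \ref{approx} we perturb them to obtain periodic minimizers. Section \ref{flat} deals with the singular set of a surface, and Section \ref{higher} with higher dimensions.

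\medskip
\noindent{\bf Notations.} $\tM$ is the universal cover of $M$ and $\Gamma$ the deck group. The number $\sys>0$ is the least displacement of a point by a nontrivial element of $\Gamma$. We write $d$ for the Riemannian and the Sasaki distances, $\pi$ for the footpoint map, and $c_v(t)\doteq\pi g^tv$. Vectors, sets and functions are lifted to $S\tM$ without change of name. For $0<\alpha\le1$, $\|\cdot\|_\alpha$ is the norm of the H\"older space $C^{0,\alpha}=C^{0,\alpha}(SM)$; thus $C^{0,1}$ is the Lipschitz space. The {\it cost} of the orbit segment $(v,t)$ is $J_f(v,t)\doteq\int_0^tf(g^sv)\,ds$. For a closed orbit $O$ we denote by $|O|$ its least period and by $\mu_O$ its invariant probability measure, which we call {\it periodic}. We set $J_f(O)\doteq|O|\int f\,d\mu_O$ and $D_O\doteq d(\cdot,O)$. The letters $C$ and $c$ denote positive constants which may change from line to line.

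\section{Periodic optimization}\label{results}

In this section we state the main theorem and deduce it from two results proved later. We also treat the flat surfaces, which need a separate argument.

Throughout the paper $M$ is a closed, connected $C^\infty$ Riemannian manifold of dimension at least two and nonpositive sectional curvature. It has {\it rank one} if the compact invariant set $\Sing$ is not all of $SM$. On a surface with curvature $K$ we have $\Sing=\{v:\ K\circ c_v\equiv0\}$, so rank one means $K\not\equiv0$. We use the following standard facts (see \cite{Ba1}, \cite{Ba2}).
\begin{itemize}
\item In $\tM$, the distance from a closed convex set is convex along geodesics, and so is the norm of a Jacobi field.
\item Two distinct geodesics of $\tM$ at bounded distance bound a flat strip.
\item Every nontrivial $\gamma\in\Gamma$ translates a geodesic, called an axis.
\item If $M$ has rank one, the geodesic flow has a dense forward orbit.
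\end{itemize}

\begin{Definition}
Let $\mathcal B$ be $C^{0,\alpha}$ or $C^1$. A function $f\in\mathcal B$ is {\rm locked} if there is a closed orbit $O$ such that $\mu_O$ is the only minimizing measure of every function in some $\mathcal B$-neighbourhood of $f$.
\end{Definition}

The locked functions form an open set by definition.

\begin{Theorem}\label{main}
Let $M$ be a surface.
\begin{itemize}
\item[(i)] For every $\alpha\in\,]0,1]$, the locked functions are open and dense in $C^{0,\alpha}$.
\item[(ii)] An open dense set of functions in $C^1$ has a periodic minimizing measure. For a residual set of functions, this is the only minimizing measure.
\end{itemize}
\end{Theorem}

\begin{Remark}{\rm
On a flat torus no function is locked in $C^1$. Indeed, a small perturbation makes the transversal derivative of $f$ have nonzero mean on $O$, and then a parallel closed geodesic does better than $O$. Hence (i) does not hold in $C^1$.}
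\end{Remark}

The proof distinguishes the functions satisfying the following hypothesis, which is open in the uniform topology.
{\it\begin{itemize}
\item[{\bf (GAP)}] No minimizing measure of $f$ is carried by $\Sing$.
\end{itemize}}

\begin{Theorem}\label{gapTPO}
Let $M$ have rank one and let $\mathcal B$ be $C^{0,\alpha}$ or $C^1$. Every $f\in\mathcal B$ satisfying {\rm(GAP)} is a limit in $\mathcal B$ of locked functions.
\end{Theorem}

Theorem \ref{gapTPO} follows at once from Proposition \ref{penal} below and from the next lemma, a version of the locking argument of \cite{YH}, \cite{HL2}. For a closed orbit $O$ and $\rho>0$, fix a smooth function $h_{O,\rho}$ with
\[
(D_O-\rho)^+\le h_{O,\rho}\le D_O,\qquad|\nabla h_{O,\rho}|\le2.
\]
To get one, approximate $D_O$ within $\rho/4$ by a smooth $2$-Lipschitz function. Then compose with a smooth $1$-Lipschitz function lying between $(s-3\rho/4)^+$ and $(s-\rho/4)^+$.

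\begin{Lemma}\label{lock}
Let $f\in C^{0,\alpha}$ and $\eps>0$, and let $\mu_O$ be minimizing for $f+\eps D_O^\alpha$.
\begin{itemize}
\item[(i)] The function $f+2\eps D_O^\alpha$ is locked in $C^{0,\alpha}$.
\item[(ii)] If $\alpha=1$, $f\in C^1$ and $O\cap\Sing=\emptyset$, then $f+4\eps h_{O,\rho}$ is locked in $C^1$ for small $\rho$.
\end{itemize}
\end{Lemma}

\pf Write $D=D_O$ and let $\psi\in C^{0,\alpha}$. The function $J_\psi(\cdot,|O|)/|O|$ is $\alpha$-H\"older, has the same integral as $\psi$ for every $\nu\in\mathcal M$, and equals $\int\psi\,d\mu_O$ on $O$. Hence
\[
\Big|\int\psi\,d(\nu-\mu_O)\Big|\le C_O\|\psi\|_\alpha\int D^\alpha d\nu .
\]
If $C_O\|\psi\|_\alpha\le\eps/2$, we get
\[
\int(f+2\eps D^\alpha+\psi)\,d(\nu-\mu_O)\ge\frac\eps2\int D^\alpha d\nu,
\]
which is positive unless $\nu=\mu_O$. This proves (i).

In case (ii) the orbit $O$ is hyperbolic, since a bounded normal Jacobi field is parallel. So there is $S>0$ with $4D\le D\circ g^S+D\circ g^{-S}$ near $O$. For small $\rho$ it follows that $4\min\{D,\rho\}\le D\circ g^S+D\circ g^{-S}$ on all of $SM$. Integrating, we find
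\[
\int h_{O,\rho}\,d\nu\ge\int\big(D-\min\{D,\rho\}\big)\,d\nu\ge\frac12\int D\,d\nu,
\]
and we conclude as before. \qed

\begin{Proposition}\label{torus}
Let $M$ be a flat surface, and let $\mathcal B$ be $C^{0,\alpha}$ or $C^1$. For an open dense set of $f\in\mathcal B$, all ergodic minimizing measures are periodic.
\end{Proposition}

\pf Take $\alpha=1$ if $\mathcal B=C^1$. The surface is finitely covered by a flat torus. Let $\nu_\theta\in\mathcal M$ be the image of the normalized area measure on the unit vectors of the torus with direction $\theta$. Every nonperiodic ergodic measure is some $\nu_\theta$. Set $\beta_\infty(f)\doteq\min_\theta\int f\,d\nu_\theta$. It suffices to show that the open set $\{\beta<\beta_\infty\}$ is dense.

Let $\theta_0$ realize $\beta_\infty(f)$. By Dirichlet's theorem there are arbitrarily large $\ell$ and directions $\theta$, with $|\theta-\theta_0|\le C\ell^{-2}$, in which the geodesics are closed and have length at most $\ell$. As $\nu_\theta$ is an average of the corresponding periodic measures, one of them satisfies
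\[
\int f\,d\mu_O\le\beta_\infty(f)+C\ell^{-2\alpha}.
\]
For $\rho=c/\ell$, with $c$ small and independent of $\ell$, the $2\rho$-neighbourhood of $\pi O$ covers at most half of the area. Add $\eps D_O^\alpha$ to $f$, or $\eps h_{O,\rho}$ in the $C^1$ case. This leaves the integral over $O$ unchanged and raises $\beta_\infty$ by at least $\eps\rho^\alpha/2$. For large $\ell$ the new function satisfies $\beta<\beta_\infty$. \qed

\noindent{\it Proof of Theorem \ref{main}.} Suppose $K\not\equiv0$, and let $\mathcal G$ be the open set of functions satisfying (GAP). A function outside $\mathcal G$ has an ergodic minimizing measure on $\Sing$, which is periodic by Theorem \ref{closed} below. Now (i) follows from Theorem \ref{gapTPO} for $f\in\mathcal G$, and from Lemma \ref{lock}(i) for $f\notin\mathcal G$. In $C^1$, the union of the set of locked functions with the complement of $\overline{\mathcal G}$ is open and dense. Each of its elements has a periodic minimizing measure.

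If $K\equiv0$, the same conclusions follow from Proposition \ref{torus} and Lemma \ref{lock}(i).

Finally, the concave continuous functional $\beta$ is G\^ateaux differentiable on a residual subset of the separable space $C^1$. At such a point all minimizing measures agree on $C^1$, so there is only one (see \cite{J1}). \qed

\section{Sub-actions}\label{subactions}

This section is devoted to the Ma\~n\'e lemma under (GAP). Here and in Section \ref{approx}, $M$ has rank one, $\alpha\in\,]0,1]$ is fixed, and $Q\doteq4^{1/\alpha}$.

\begin{Theorem}\label{mane}
Let $f\in C^{0,\alpha}$ satisfy {\rm(GAP)}. Then there are $u,l\in C^{0,\alpha}$, with $l\ge0$, such that
\begin{equation}\label{coh}
J_f(v,t)-t\beta(f)=u(g^tv)-u(v)+J_l(v,t)\qquad\forall v\in SM,\ \forall t\ge0.
\end{equation}
In particular, $u$ solves {\rm(\ref{sub})}.
\end{Theorem}

\subsection{Chains}

In place of hyperbolicity we use the following form of strict convexity.

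\begin{Lemma}\label{three}
Let $\Lambda\subset SM\setminus\Sing$ be compact. There is $T_\Lambda\ge1$ such that, for every $v\in S\tM$ lying over $\Lambda$ and every complete geodesic $\sigma$ of $\tM$, the function $\varphi(t)=d(c_v(t),\sigma)$ satisfies
\[
\max\{\varphi(-T),\varphi(T)\}\ge\varphi(0)+Q\min\{\varphi(0),1\}\qquad\forall T\ge T_\Lambda.
\]
\end{Lemma}

\pf By convexity it is enough to find $k\ge1$ such that
\[
\max_{|t|\le k}\varphi\ge\varphi(0)+k^{-1}\min\{\varphi(0),1\}
\]
always holds; one then takes $T_\Lambda=Qk^2$. Suppose that $v_k,\sigma_k,\varphi_k$ violate this inequality for each integer $k$. Then $\varphi_k(0)>0$. Using $\Gamma$ and passing to a subsequence, we may assume that $v_k\to v$, with $v$ over $\Lambda$, and that one of the following cases occurs.

{\it Case 1}: $\varphi_k(0)\ge r>0$. The closed $(\varphi_k(0)-r)$-neighbourhoods of the $\sigma_k$ are convex. They subconverge to a closed convex set $X$ such that $d(c_v(t),X)\le r$ for all $t$, with equality at $t=0$. A bounded convex function on $\R$ is constant, so $d(c_v(t),X)\equiv r$. The segments joining the projections of $c_v(\pm t)$ on $X$ subconverge to a geodesic in $X$ at bounded distance from $c_v$. The two geodesics bound a flat strip, so $v\in\Sing$, a contradiction.

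{\it Case 2}: $\varphi_k(0)\to0$. Since $\varphi_k(1)\le2\varphi_k(0)$, we can parametrize $\sigma_k$ so that $d(\dot\sigma_k(0),v_k)=O(\varphi_k(0))$. The differences between $\sigma_k$ and $c_{v_k}$, divided by $\varphi_k(0)$, subconverge to a Jacobi field along $c_v$. Its normal part $Y$ satisfies $|Y(t)|=\lim\varphi_k(t)/\varphi_k(0)\le1=|Y(0)|$. So $|Y|$ is constant and $Y$ is parallel, again a contradiction. \qed

Fix $T\ge1$. A {\it chain} is a sequence of orbit segments $(v_i,t_i)$, $0\le i<n$, with $t_i\ge T$. Its {\it jumps} are $\delta_i\doteq d(g^{t_i}v_i,v_{i+1})$. Here $v_n\doteq g^{t_{n-1}}v_{n-1}$ if the chain is {\it open}, and $v_n\doteq v_0$ if it is {\it closed}. A chain with small jumps lifts to $S\tM$ with the same jumps. A closed chain, repeated periodically, lifts to a bi-infinite chain with $v_{i+n}=\gamma v_i$ for some $\gamma\in\Gamma$. We call a chain {\it fine} if $t_i\le2T$ for all $i$. Every chain can be subdivided into a fine one without adding jumps.

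\begin{Lemma}\label{compare}
There are $\delta_*,C>0$, depending on $M$ and $T$, with the following property. Consider a lifted fine chain, a geodesic $\sigma$ and numbers $s_0,\dots,s_n$. Suppose that all jumps and all distances $e_i=d(\pi v_i,\sigma(s_i))$ are at most $\delta_*$. Then, after reversing $\sigma$ if necessary, the $s_i$ increase, and for all $\psi\in C^{0,\alpha}$
\[
\Big|\int_{s_0}^{s_n}\psi(\dot\sigma(s))\,ds-\sum_iJ_\psi(v_i,t_i)\Big|\le C\|\psi\|_\alpha\Big(\sum_{i=0}^ne_i^\alpha+\sum_i\delta_i^\alpha\Big).
\]
\end{Lemma}

\pf The ends of the $i$-th segment lie within $\eps_i=e_i+e_{i+1}+\delta_i$ of $\sigma(s_i)$ and $\sigma(s_{i+1})$. The length and the initial vector of a geodesic segment are uniformly Lipschitz functions of its ends, as long as the length is in $[T/2,3T]$. So $|s_{i+1}-s_i|$ differs from $t_i$ by $O(\eps_i)$, and $v_i$ is $O(\eps_i)$-close to $\pm\dot\sigma(s_i)$, with the sign of $s_{i+1}-s_i$. This sign does not depend on $i$, because $g^{t_i}v_i$ is close to $v_{i+1}$. The two integrals over the $i$-th segment therefore differ by at most $C\|\psi\|_\alpha\eps_i^\alpha$. \qed

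\begin{Lemma}\label{straight}
Let $\Lambda\subset SM\setminus\Sing$ be compact and $T\ge T_\Lambda$. There are $\bar\delta,C>0$ such that the following holds for every chain with $v_0,\dots,v_{n-1}\in\Lambda$ and jumps at most $\bar\delta$.
\begin{itemize}
\item[(i)] If the chain is closed, then $\gamma\ne{\rm id}$, and an axis $\sigma$ of $\gamma$ satisfies $d(\pi v_i,\sigma)\le C\max_j\delta_j$ for all $i$. If the chain is also fine, there are a closed orbit $O$ and an integer $j\ge1$ such that
\[
\Big|jJ_\psi(O)-\sum_iJ_\psi(v_i,t_i)\Big|\le C\|\psi\|_\alpha\sum_i\delta_i^\alpha\qquad\forall\psi\in C^{0,\alpha}.
\]
\item[(ii)] Let the chain be open and fine, and let $x,x'\in\tM$ lie within $\rho\le\bar\delta$ of $\pi v_0$ and $\pi v_n$, respectively. Then the geodesic segment $(w,t)$ from $x$ to $x'$ satisfies
\[
\Big|J_\psi(w,t)-\sum_iJ_\psi(v_i,t_i)\Big|\le C\|\psi\|_\alpha\Big(\rho^\alpha+\sum_i\delta_i^\alpha\Big)\qquad\forall\psi\in C^{0,\alpha}.
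\]
\end{itemize}
\end{Lemma}

\pf For any geodesic $\sigma$, put $\varphi_i(t)=d(c_{v_i}(t),\sigma)$ and $e_i=\varphi_i(0)$. By convexity,
\begin{align*}
\varphi_i(T)&\le\max\{e_i,e_{i+1}\}+\delta_i,\\
\varphi_i(-T)&\le\varphi_{i-1}(t_{i-1}-T)+C\delta_{i-1}\le\max\{e_{i-1},e_i\}+C\delta_{i-1}.
\end{align*}
So Lemma \ref{three} gives, at every index other than the two ends of an open chain,
\begin{equation}\label{maxp}
e_i+Q\min\{e_i,1\}\le\max\{e_{i-1},e_i,e_{i+1}\}+C(\delta_{i-1}+\delta_i).
\end{equation}
If the largest $e_i$ is attained at such an index and $\bar\delta$ is small, (\ref{maxp}) shows that it is at most $C\max_j\delta_j$.

Let the chain be closed. If $\gamma={\rm id}$, then $(e_i)$ is periodic for every $\sigma$, so every geodesic passes close to $\pi v_0$, which is absurd. Thus $\gamma$ has an axis $\sigma$, for which $(e_i)$ is periodic, and the first claim follows. In case (ii), let $\sigma$ pass through $x$ and $x'$, so that $e_0,e_n\le\rho$.

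In both cases $e_i\le C\bar\delta\le1$ for all $i$, and (\ref{maxp}) implies
\[
4e_i^\alpha\le e_{i-1}^\alpha+e_{i+1}^\alpha+C(\delta_{i-1}^\alpha+\delta_i^\alpha).
\]
Summing, we get $\sum e_i^\alpha\le C\sum\delta_i^\alpha$ over a period in case (i), and $\sum e_i^\alpha\le C(\rho^\alpha+\sum\delta_i^\alpha)$ in case (ii). Now apply Lemma \ref{compare}. For $\sigma(s_i)$ take the projection of $\pi v_i$ on $\sigma$, except that $\sigma(s_0)=x$ and $\sigma(s_n)=x'$ in case (ii). In case (i) we have $\sigma(s_n)=\gamma\sigma(s_0)$, so $\dot\sigma$ covers a closed orbit a whole number of times on $[s_0,s_n]$. \qed

\subsection{The value function}

Let $f$ satisfy (GAP), and assume without loss of generality that $\beta(f)=0$. Then
\begin{equation}\label{turn}
J_f(v,t)\to+\infty\quad\text{as }t\to+\infty,\text{ uniformly for }v\in\Sing.
\end{equation}
Indeed, otherwise the empirical measures of long singular segments would accumulate on some $\mu\in\mathcal M$, carried by $\Sing$, with $\int f\,d\mu\le0$.

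\begin{Proposition}\label{bounded}
There is $C_0>0$ such that $J_f(v,t)\ge-C_0$ for all $v\in SM$ and $t\ge0$.
\end{Proposition}

\pf Replacing $f$ by $J_f(\cdot,T_0)/T_0$ changes all costs by a bounded amount and preserves $\int f\,d\mu$ for $\mu\in\mathcal M$. So, by (\ref{turn}), we may assume that $f>a$ on $\Sing$ for some $a>0$. Let $\Lambda=\{f\le a\}$ and $T=T_\Lambda$.

Given a segment of negative cost, pass to a subsegment $(v,t)$ of least cost. We may assume $t\ge T$. All initial and final parts of $(v,t)$ have nonpositive cost. Hence $f(v)\le0$ and $f(g^tv)\le0$, and any such part of length $r$ spends time at least $\eta r$ in $\Lambda$, where $\eta=a/(a+\|f\|_\infty)$.

Fix a small $\delta>0$. Since there is a dense forward orbit, we can find a segment $(w,\tau)$ with
\[
d(w,g^tv)\le\delta,\qquad d(g^\tau w,v)\le\delta,\qquad T\le\tau\le\tau_0,
\]
where $\tau_0$ is independent of $(v,t)$. For small $\delta$ we have $w\in\Lambda$. Apply Lemma \ref{straight}(i) to the closed chain $(v,t),(w,\tau)$. By convexity, both segments lie within $C\delta\le\min\{1,\delta_*\}$ of an axis $\sigma$.

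Let $\varphi(s)=d(c_v(s),\sigma)$ attain its minimum over $[0,t]$ at $s_*$. Then $\varphi$ is nonincreasing on $[0,s_*]$. If $s\in[T,s_*-T]$ and $g^sv\in\Lambda$, Lemma \ref{three} gives $\varphi(s)\le\varphi(s-T)/2$. For $r\le s_*$, the interval $[T,r-T]$ contains at least $\eta r/T-2$ such times at mutual distances at least $T$. Arguing in the same way on $[s_*,t]$, we obtain
\[
\varphi(r)\le4\cdot2^{-\eta\min\{r,\,t-r\}/T}\qquad\forall r\in[0,t].
\]

Subdivide the chain into a fine one and apply Lemma \ref{compare} over one period, with the projections on $\sigma$. The sum $\sum e_i^\alpha$ is bounded independently of $(v,t)$, by the last estimate and because $\tau\le\tau_0$. Closed orbits have nonnegative cost, so $J_f(v,t)+J_f(w,\tau)\ge-C$. Since $|J_f(w,\tau)|\le\tau_0\|f\|_\infty$, the proof is complete. \qed

\noindent{\it Proof of Theorem \ref{mane}.} By (\ref{turn}), for large $T_0$ the compact set
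\[
\Lambda=\{v:\ J_f(v,T_0)\le2C_0\}
\]
misses $\Sing$. Fix $T\ge\max\{T_0,T_\Lambda\}$, and put $G=g^T$ and $F=J_f(\cdot,T)$. By Proposition \ref{bounded}, $F\ge-C_0$ everywhere and $F\ge C_0$ outside $\Lambda$. For $L>0$ consider the value function
\[
U(x)\doteq\inf\Big\{\sum_{i=0}^{n-1}\big[F(x_i)+L\,d(Gx_i,x_{i+1})^\alpha\big]:\ n\ge1,\ x_0,\dots,x_n\in SM,\ x_n=x\Big\}.
\]

We claim that $U\ge-C_0$ if $L$ is large. Call an index $i$ {\it bad} if $x_i\notin\Lambda$ or $d(Gx_i,x_{i+1})>\bar\delta$. If $L\bar\delta^\alpha\ge2C_0$, each bad index contributes at least $C_0$ to the sum. A maximal run of the other indices, with its last jump discarded, is an open fine chain starting each segment in $\Lambda$. If $L\ge C\|f\|_\alpha$, Lemma \ref{straight}(ii) with $\rho=0$ shows that the run contributes at least the cost of an orbit segment, hence at least $-C_0$. The number of runs exceeds the number of bad indices by at most one. This proves the claim.

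Thus $U$ is a finite infimum of functions of $x$ with $\alpha$-H\"older constant $L$, so $U\in C^{0,\alpha}$. Clearly $U\circ G\le U+F$. Set
\[
l\doteq\frac{F+U-U\circ G}{T}\ge0,\qquad u(v)\doteq\frac1T\int_0^T\big[U(g^sv)-J_f(v,s)\big]\,ds .
\]
Both functions are $\alpha$-H\"older. Differentiation gives $\frac d{dt}u(g^tv)=(f-l)(g^tv)$, which is (\ref{coh}). \qed

\section{Periodic approximations}\label{approx}

Here we complete the proof of Theorem \ref{gapTPO}. We find closed orbits whose cost is small compared with their distance from themselves, and we show that they solve a penalized problem.

Let $f\in C^{0,\alpha}$ satisfy (GAP), and let $l\ge0$ be given by Theorem \ref{mane}. Then $\beta(l)=0$, and $f+h$ and $l+h$ have the same minimizing measures for every continuous $h$. Write $A(O)\doteq J_l(O)$. By (\ref{turn}) we can fix $T_0$ such that $\Lambda\doteq\{v:\ J_l(v,T_0)\le1\}$ misses $\Sing$. We also fix $T\ge\max\{T_0,T_\Lambda\}$. Since $l\ge0$,
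\begin{equation}\label{inside}
|O|\ge T,\quad A(O)\le1\qquad\Longrightarrow\qquad O\subset\Lambda.
\end{equation}

\subsection{Closed orbits of small cost}

\begin{Proposition}\label{BQ}
For every $k\ge1$ we have $\inf_O|O|^kA(O)=0$.
\end{Proposition}

\pf Let $Z$ be the support of a minimizing measure. Then $l=0$ on $Z$, and $Z\subset\Lambda$. Partition $Z$ into finitely many sets of diameter less than a small number $\rho_0$. Let $W_n$ be the set of itineraries of length $n$ of the points of $Z$ under $G=g^T$. Since $|W_{n+n'}|\le|W_n||W_{n'}|$, there is $\chi\ge0$ with
\[
e^{\chi n}\le|W_n|\le e^{\chi n+o(n)}.
\]

Let $n=2m+1$, and let $x,y\in Z$ have the same itinerary of length $n$. They have lifts that are $\rho_0$-close at the times $iT$, $0\le i\le2m$. For $\varphi(t)=d(c_x(t),c_y(\R))$, Lemma \ref{three} gives
\[
Q\varphi(iT)\le\max\{\varphi((i-1)T),\varphi((i+1)T)\}\qquad(0<i<2m).
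\]
By induction, $\varphi(iT)\le Q^{-\min\{i,2m-i\}}$. Using this for $i=m$ and $i=m+1$, and recalling that $G^mx$ is close to $G^my$, we get
\begin{equation}\label{mid}
d(G^mx,g^sG^my)\le CQ^{-m}\quad\text{for some }|s|\le1.
\end{equation}

Consider the directed graph on $W_n$ with an edge $w\to w'$ whenever $ww'\in W_{2n}$. Every vertex has an outgoing edge, so there is a cycle. Let $p$ be the least length of a cycle, and $q=\lfloor p/2\rfloor$. A path with $q$ vertices has no repeated vertex. It is also determined by its set of vertices, since two vertices occurring in both orders would give a cycle of length at most $2q-2$. Therefore, if $q\ge1$,
\[
e^{\chi nq}\le|W_{nq}|\le\binom{|W_n|}{q}\le\Big(\frac{e|W_n|}q\Big)^q.
\]
Hence $p\le e^{o(m)}$.

Let $w_0,\dots,w_p=w_0$ be a shortest cycle, and let $z_j\in Z$ have itinerary $w_jw_{j+1}$. By (\ref{mid}), $G^mz_{j+1}$ lies within $CQ^{-m}$ of $g^{nT+s_j}G^mz_j$ for some $|s_j|\le1$. The segments $(G^mz_j,nT+s_j)$ thus form a closed chain in $Z$, of zero cost. Subdivide it and apply Lemma \ref{straight}(i) with $\psi=l$ and $\psi=1$. For large $m$ we obtain $O$ with $A(O)\le Cp\,4^{-m}$ and $|O|\le Cpm$. Now let $m\to\infty$. \qed

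Let $\Delta(O)>0$ be the minimum of $1$ and the least distance between two distinct lifts of $O$ to $S\tM$.

\begin{Proposition}\label{good}
Suppose that $l$ has no periodic minimizing measure. Then for every $N\ge1$ there is a closed orbit $O\subset\Lambda$ with $|O|\ge6T$ and $N A(O)\le\Delta(O)^\alpha$.
\end{Proposition}

\pf By compactness, $A$ has a positive lower bound on the closed orbits of period at most $6T$. So, if $A(O)$ is small enough, then $|O|\ge6T$, and $O\subset\Lambda$ by (\ref{inside}). Suppose also that $\Delta(O)^\alpha<NA(O)$, so that $\Delta(O)$ is small.

Take two vectors on distinct lifts of $O$ at distance $\Delta(O)$. After exchanging them if necessary, they project to $v$ and $g^tv$ with $0\le t\le|O|/2$. Since the lifts are distinct, $t\ge\sys-\Delta(O)\ge\sys/2$. If $t<T$, replace $t$ by one of its multiples in $[T,2T]$. In either case,
\[
T\le t\le|O|/2,\qquad d(v,g^tv)\le C\Delta(O).
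\]
Lemma \ref{straight}(i), applied to a subdivision of the closed chain $(v,t)$, yields $O'$ with
\begin{equation}\label{split}
|O'|\le\tfrac23|O|,\qquad A(O')\le A(O)+C\Delta(O)^\alpha\le(1+CN)A(O).
\end{equation}

Choose $k$ with $(2/3)^k(1+CN)\le1$. For $a>0$, the family $\{O:\ |O|^kA(O)\le a\}$ is nonempty by Proposition \ref{BQ}. Its members have $A(O)\le a\,\sys^{-k}$, so the argument above applies to them if $a$ is small. If none of them satisfied the statement, (\ref{split}) would give arbitrarily short orbits in the family. This contradicts $|O|\ge\sys$. \qed

\subsection{Penalized problems}

\begin{Proposition}\label{penal}
For every $\eps>0$ there is a closed orbit $O$, disjoint from $\Sing$, such that $\mu_O$ is minimizing for $f+\eps D_O^\alpha$.
\end{Proposition}

\pf If $f$ has a periodic minimizing measure, we take its orbit. Otherwise let $O$ be given by Proposition \ref{good}, with $N$ to be chosen. Drop $O$ from the notation $A,\Delta,D$, and set
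\[
a=A/|O|\le A,\qquad h=l+\eps D^\alpha-a,\qquad\rho=(a/\eps)^{1/\alpha},\qquad r=\kappa\Delta.
\]
Here $\kappa<1/2$ is a small constant depending only on $M$. Let $L_1$ be a Lipschitz constant of the maps $g^s$, $|s|\le1$. Since $\rho^\alpha\le\Delta^\alpha/(N\eps)$, for large $N$ we have $\rho<r/L_1$ and $\rho\le\min\{\bar\delta,1\}$. Notice that $\int h\,d\mu_O=0$, and that $h\ge0$ where $D\ge\rho$.

Fix $x\in SM$ and $S>0$. Let $I$ be a component of $\{t\in[0,S]:\ D(g^tx)<r\}$ on which $D(g^tx)\le\rho$ at some time. Let $t_1$ and $t_2$ be the first and the last such times in $I$. We claim that
\begin{equation}\label{loss}
\int_{t_1}^{t_2}(l-a)(g^tx)\,dt\ge-A-C\rho^\alpha .
\end{equation}
If $t_2-t_1\le3T$, this holds because $l\ge0$ and $3Ta\le A$.

Suppose $t_2-t_1>3T$. Since $2r<\Delta$, for $t\in I$ a lift of $g^tx$ stays $r$-close to a single lift $\dot\sigma$ of $O$. The points $c_x(t_1)$ and $c_x(t_2)$ lie within $\rho$ of points $\sigma(s_1)$ and $\sigma(s_2)$. As $\kappa$ is small, the two geodesics run in the same direction, so $s_2-s_1\ge T$. A subdivision of $\dot\sigma|_{[s_1,s_2]}$ is an open fine chain in $\Lambda$ without jumps. By Lemma \ref{straight}(ii), the left side of (\ref{loss}) is at least
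\[
\int_{s_1}^{s_2}(l-a)(\dot\sigma(s))\,ds-C\rho^\alpha.
\]
In this integral whole periods contribute zero, and the remainder contributes at least $-a|O|=-A$. This proves (\ref{loss}).

If $S\notin I$, then $D(g^{t_3}x)=r$ at the right end $t_3$ of $I$. Hence $D(g^tx)\ge r/L_1>\rho$ on $[t_3-1,t_3]$, and this interval comes after $t_2$. It follows that
\[
\int_Ih(g^tx)\,dt\ge\eps\Big(\frac\kappa{L_1}\Big)^\alpha\Delta^\alpha-2A-\frac{CA}\eps\ge0,
\]
provided that $N$ is large in terms of $\eps$ and $l$.

At most one component contains $S$, and $h(g^tx)\ge0$ outside the components considered. Thus $J_h(x,S)\ge-A-C\rho^\alpha$ for all $x$ and $S$. Integrating against $\nu\in\mathcal M$ and letting $S\to\infty$, we get $\int h\,d\nu\ge0=\int h\,d\mu_O$. \qed

\section{Flat geodesics}\label{flat}

In this section we prove the remaining ingredient of Theorem \ref{main}.

\begin{Theorem}\label{closed}
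Let $M$ be a surface with $K\not\equiv0$. Then every ergodic measure carried by $\Sing$ is periodic.
\end{Theorem}

We compare an upper and a lower bound for the volume of the vectors surrounded by a long, almost flat strip. Passing to a double cover, we may assume that $M$ is oriented, of genus at least two. Let $\vol$ be the Liouville probability measure. It is invariant under the flow and under the rotations $R_\theta$ of the fibres. For $\delta,T>0$, define
\[
E(\delta,T)\doteq\{v:\ |K|\le T^{-2}\text{ on the closed $\delta$-neighbourhood of }c_v([-T,T])\},
\]
and $m(\delta,T)\doteq\vol\,E(\delta,T)$.

Let $v\in E(\delta,T)$. Let $w$ be obtained from $v$ by parallel transport along a geodesic of length $a$, followed by a rotation through $\theta$, where $a+T|\theta|<\delta/2$. Then, in $\tM$,
\begin{equation}\label{jac}
d(c_w(t),c_v(t))\le2(a+|t\theta|)\qquad\forall\,|t|\le T.
\end{equation}
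To see this, join $v$ to $w$ using the data $(sa,s\theta)$, $s\in[0,1]$. As long as the geodesics stay in the neighbourhood where $|K|\le T^{-2}$, the variation field has norm at most
\[
a\cosh(t/T)+T|\theta|\sinh(|t|/T)\le2(a+|t\theta|).
\]
This is less than $\delta$, so they never leave that neighbourhood.

\subsection{Upper bound}

\begin{Proposition}\label{upper}
There are $b,C>0$ such that $m(\delta,T)\le C\delta^{-1}T^{-b}$ for all $T>0$ and $0<\delta\le2\,{\rm diam}\,M$.
\end{Proposition}

\pf We first prove that
\begin{equation}\label{rec}
3\,m(\delta,T)\le2\,m\Big(\frac{99}{100}\delta,\frac T{100}\Big)+m\Big(\frac{33}{32}\delta,\frac T8\Big)\qquad\text{if }T\ge9\delta.
\end{equation}
Put $E=E(\delta,T)$, $E'=E(\frac{99}{100}\delta,\frac T{100})$ and $\theta=\delta/(4T)$. Clearly $E\subset E'$, and (\ref{jac}) gives $R_{\pm\theta}E\subset E'$. So $R_\theta$ maps $\{v\in E:\ R_\theta v\notin E\}$ into $E'\setminus E$, and likewise for $-\theta$. Consequently the set
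\[
E''=\{v\in E:\ R_\theta v\in E,\ R_{-\theta}v\in E\}
\]
has volume at least $3\,\vol E-2\,\vol E'$.

Let $v\in E''$, $w=R_{\pm\theta}v$ and $t\in[T/4,3T/4]$. By (\ref{jac}), the segment $c_w([0,T])$ crosses the perpendicular to $c_v$ at $c_v(t)$, at a distance $y\le\delta/2$ from $c_v$. The exponential map at $\pi v$ does not decrease distances, so $y\ge t\sin\theta\ge\delta/32$. The two choices of sign give crossings on opposite sides of $c_v$. Hence each point of this perpendicular within $\frac{33}{32}\delta$ of $c_v(t)$ lies within $\delta$ of $c_v(t)$ or of one of the two crossing points. Since $v$ and $R_{\pm\theta}v$ belong to $E$, we have $|K|\le T^{-2}$ at all these points.

As $\frac{33}{32}\delta\le T/8$, these points cover the $\frac{33}{32}\delta$-neighbourhood of $c_v([3T/8,5T/8])$. Thus $g^{T/2}E''\subset E(\frac{33}{32}\delta,\frac T8)$, which proves (\ref{rec}).

Since $\frac{200}{99}+\frac{32}{33}<3$, we can fix $b>0$ with
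\begin{equation}\label{b}
\tfrac{200}{99}\,100^b+\tfrac{32}{33}\,8^b\le3.
\end{equation}
Let $d_M={\rm diam}\,M$, and choose $T_*\ge9d_M$ with $T_*^{-2}<\max|K|$. We prove the bound with $C=2d_MT_*^b$ for $T\le8^kT_*$, by induction on $k$. For $k=0$ it follows from $m\le1$. Let $T>T_*$. If $\delta\ge d_M$, then $E(\delta,T)$ is empty. If $\delta<d_M$, the bound follows from (\ref{rec}), the inductive hypothesis and (\ref{b}). \qed

\subsection{Lower bound}

\begin{Proposition}\label{lower}
There is $c>0$ with the following property. If $T\ge4$, $\delta<\min\{1,\sys\}/8$ and $E(2\delta,T)$ contains a nonperiodic orbit, then $m(\delta,T)\ge c\,\delta^3$.
\end{Proposition}

\pf Let $\sigma$ be a lift to $\tM$ of the corresponding geodesic. For $i\in\mathbb Z$ put
\[
B_i=\{w\in S\tM:\ d(c_w(t),\sigma(i+t))\le\delta\ \ \forall\,|t|\le T\}.
\]
Each $B_i$ projects injectively into $E(\delta,T)$. By (\ref{jac}) it contains the vectors obtained from $\dot\sigma(i)$ with $a\le\delta/4$ and $|\theta|\le\delta/(4T)$. So its projection has volume at least $c\,\delta^3/T$. It is therefore enough to find $i$ such that the projections of the $B_{i+j}$, $0\le j\le T/4$, are pairwise disjoint.

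Suppose there is no such $i$. Then for every $i$ there are $\gamma_i\in\Gamma$ and $p_i\in[1,T/4]$ with
\[
d(\gamma_i\sigma(t),\sigma(t+p_i))\le2\delta\qquad\text{for }|t-i|\le3T/4.
\]
Here $\gamma_i\ne{\rm id}$, because $2\delta<1$. Both $\gamma_i\gamma_{i+1}\sigma(i)$ and $\gamma_{i+1}\gamma_i\sigma(i)$ lie within $4\delta$ of $\sigma(i+p_i+p_{i+1})$. Since $8\delta<\sys$, the elements $\gamma_i$ and $\gamma_{i+1}$ commute.

In a surface group of genus at least two, commuting nontrivial elements lie in the same maximal cyclic subgroup, and this subgroup is unique. So all the $\gamma_i$ are powers of a single element $\gamma$. The exponents are bounded, because $\gamma_i$ moves $\sigma(i)$ by at most $T$. Hence a fixed nontrivial power of $\gamma$ moves all points of $\sigma$ by a bounded amount, and so it fixes the two ideal endpoints of $\sigma$. Its only ideal fixed points are the endpoints of an axis of $\gamma$, since $\tM$ is equivariantly quasi-isometric to the hyperbolic plane.

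Thus $\sigma$ is parallel to that axis. On a surface at most two geodesics are parallel to the axis at a given distance, so $\gamma^2$ preserves $\sigma$. The orbit is then periodic, a contradiction. \qed

\noindent{\it Proof of Theorem \ref{closed}.} Let $Z\subset\Sing$ be the support of a nonperiodic ergodic measure. Then $Z$ contains a nonperiodic orbit. Moreover, no point of $Z$ has a neighbourhood that meets $Z$ only in one orbit arc. Indeed, that arc would have positive measure, and the measure would be periodic.

We claim that $K$ vanishes to infinite order on $\pi Z$. Let $v\in Z$, and use Fermi coordinates $(t,y)$ along $c_v$. Suppose that $k$ is the least integer such that $\partial_y^kK(t_0,0)\ne0$ for some $t_0$. Then $K=y^kK_1$ with $K_1(t_0,0)\ne0$. So, near $c_v(t_0)$, the curvature vanishes only on $c_v$. Every singular vector close to $g^{t_0}v$ then lies on the orbit arc through $g^{t_0}v$, which we have excluded. This proves the claim.

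By Taylor's formula, $|K|\le C_N\,d(\cdot,\pi Z)^N$ for every $N$. Thus $Z\subset E(2\delta,T)$ for $\delta=c_NT^{-2/N}$, with a suitable $c_N>0$. For large $T$, Propositions \ref{upper} and \ref{lower} give
\[
c_N^4\,T^{-8/N}=\delta^4\le CT^{-b}.
\]
This is false if $N>8/b$ and $T$ is large. \qed

\section{Higher dimensions}\label{higher}

In any dimension, Theorem \ref{gapTPO} reduces the problem to the singular set.

\begin{Corollary}\label{reduce}
Let $M$ have rank one and $\Sing\ne\emptyset$. Suppose that, for the flow restricted to $\Sing$, the functions with a periodic minimizing measure are dense in $C^{0,\alpha}(\Sing)$. Then the locked functions are open and dense in $C^{0,\alpha}(SM)$.
\end{Corollary}

\pf H\"older functions extend from $\Sing$ to $SM$ with the same norm. So any $f$ can be approximated by functions whose restriction to $\Sing$ has a periodic minimizing measure. Such a function either satisfies (GAP) or is minimized by that measure on all of $SM$. Apply Theorem \ref{gapTPO} in the first case and Lemma \ref{lock}(i) in the second. \qed

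\begin{Example}{\rm
Suppose that $M$ has dimension three and negative curvature outside an embedded, totally geodesic flat two-torus, as in Heintze's examples (see \cite{BCFT}). Then $\Sing$ is the unit tangent bundle of the torus. By Proposition \ref{torus} and Corollary \ref{reduce}, the locked functions are open and dense in $C^{0,\alpha}$.}
\end{Example}

Without some hypothesis on $\Sing$ the conclusion fails, in all the usual function spaces. We use twisted flat tubes, which were constructed in \cite{CLMT} for a different purpose, and a crossing argument like that of \cite{CS1}.

\begin{Theorem}\label{fail}
For every $n\ge3$ there are a closed rank one $n$-manifold $M$ and a smooth function $f$ on $SM$ such that no continuous function $f'$ with $\|f'-f\|_\infty<1/4$ has a periodic minimizing measure.
\end{Theorem}

\pf Take a closed orientable hyperbolic $n$-manifold and a shortest closed geodesic, of length $\ell$. This geodesic is simple. A thin tube around it is the quotient of $\{(x,z)\in\R^{n-1}\times\R:\ r=|x|<2R\}$, with the metric
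\[
dr^2+a(r)^2g_{S^{n-2}}+b(r)^2dz^2,\qquad a=\sinh,\quad b=\cosh,
\]
by a map $(x,z)\mapsto(Hx,z+\ell)$, where $H\in SO(n-1)$. Elements of infinite order are dense in $SO(n-1)$, and tubes with nearby $H$ can be identified so that their metrics are $C^2$-close. Interpolating between two such metrics on $R<r<2R$ keeps the curvature negative. So we may assume that $H$ has infinite order on the tube $r\le R$.

Now cut off $a''$ and $b''$ near $r=0$. Correct them by small functions supported in $]R/3,2R/3[$, so that their integrals over $[0,R]$ against $1$ and $r$ are unchanged. This gives smooth convex functions $a,b$, unchanged near $R$, with $a(r)=r$ and $b(r)=1$ near $0$. The curvature operator is diagonal, with entries among
\[
-\frac{a''}a,\qquad-\frac{b''}b,\qquad-\frac{a'b'}{ab},\qquad\frac{1-a'^2}{a^2},
\]
all of which are nonpositive. The resulting manifold $M$ has rank one, and for some $\rho>0$ the tube $|x|<2\rho$ is flat.

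The vectors with a finite $H$-orbit form a proper invariant subspace $P\subset\R^{n-1}$. Choose $x_0\perp P$ with $|x_0|=\rho$, and let $X$ be the closure of its $H$-orbit. Let $\Omega$ be the part of the tube where $d(x,X)<\rho/100$. Take a smooth $f:M\to[0,1]$ which vanishes where $x\in X$ and equals $1$ outside $\Omega$, and regard it as a function on $SM$. The geodesic $t\mapsto(x_0,t)$ has zero cost, so $\beta(f)=0$.

Consider a closed geodesic that meets $\Omega$. Each of its passages through the flat tube lifts to a straight line. On a passage meeting $\Omega$ the component $x$ is not constant. Otherwise the geodesic would stay in the tube, and being closed it would have $x\in P$, whereas $d(P,X)=\rho$.

So $x$ runs at constant speed along a chord of the ball $|x|<2\rho$, and this chord has length at least $\rho$. The part of the chord in the shell $0.99\rho<|x|<1.01\rho$ has length at most
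\[
2\rho\sqrt{1.01^2-0.99^2}=0.4\rho.
\]
Hence every closed geodesic spends more than half of its time outside $\Omega$, and $\int f\,d\mu_O\ge1/2$ for all $O$. If $\|f'-f\|_\infty<1/4$, we conclude that $\beta(f')<1/4<\int f'd\mu_O$ for all $O$. \qed

\begin{thebibliography}{99}

\bibitem{Ba1} W. Ballmann, {\it Axial isometries of manifolds of non-positive curvature}, Math. Ann. 259 (1982).

\bibitem{Ba2} W. Ballmann, {\it Lectures on spaces of nonpositive curvature}, Birkh\"auser, 1995.

\bibitem{Bo} T. Bousch, {\it Le lemme de Ma\~n\'e-Conze-Guivarc'h pour les syst\`emes amphi-dynamiques rectifiables}, Ann. Fac. Sci. Toulouse Math. 20 (2011).

\bibitem{BQ} X. Bressaud, A. Quas, {\it Rate of approximation of minimizing measures}, Nonlinearity 20 (2007).

\bibitem{BCFT} K. Burns, V. Climenhaga, T. Fisher, D. J. Thompson, {\it Unique equilibrium states for geodesic flows in nonpositive curvature}, Geom. Funct. Anal. 28 (2018).

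\bibitem{CLMT} D. Constantine, J.-F. Lafont, D. B. McReynolds, D. J. Thompson, {\it Fat flats in rank one manifolds}, arXiv:1704.00857.

\bibitem{C} G. Contreras, {\it Ground states are generically a periodic orbit}, Invent. Math. 205 (2016).

\bibitem{CS1} Y. Coud\`ene, B. Schapira, {\it Counterexamples in nonpositive curvature}, arXiv:1004.5272.

\bibitem{CS2} Y. Coud\`ene, B. Schapira, {\it Generic measures for geodesic flows on nonpositively curved manifolds}, arXiv:1401.5282.

\bibitem{GG} B. Gao, R. Gao, {\it On ergodic optimization for unimodal maps}, arXiv:2405.18083.

\bibitem{HJ1} W. Huang, O. Jenkinson, L. Xu, Y. Zhang, {\it Typical periodic optimization for dynamical systems: symbolic dynamics}, Invent. Math. (2026), arXiv:2603.07224.

\bibitem{HJ2} W. Huang, O. Jenkinson, L. Xu, Y. Zhang, {\it Beta-shifts without typical periodic optimization}, arXiv:2610.03619.

\bibitem{HL1} W. Huang, Z. Lian, X. Ma, L. Xu, Y. Zhang, {\it Ergodic optimization theory for a class of typical maps}, arXiv:1904.01915.

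\bibitem{HL2} W. Huang, Z. Lian, X. Ma, L. Xu, Y. Zhang, {\it Ergodic optimization theory for Axiom A flows}, arXiv:1904.10608.

\bibitem{HO} B. R. Hunt, E. Ott, {\it Optimal periodic orbits of chaotic systems}, Phys. Rev. Lett. 76 (1996).

\bibitem{J1} O. Jenkinson, {\it Ergodic optimization}, Discrete Contin. Dyn. Syst. 15 (2006).

\bibitem{J2} O. Jenkinson, {\it Ergodic optimization in dynamical systems}, Ergodic Theory Dynam. Systems 39 (2019).

\bibitem{LZ} Z. Li, Y. Zhang, {\it Ground states and periodic orbits for expanding Thurston maps}, Math. Ann. 391 (2025).

\bibitem{LWW} Q. Liu, T. Wang, W. Wu, {\it Maximal measures for flows with nonuniform structure}, arXiv:2602.06428.

\bibitem{LRR} A. O. Lopes, V. A. Rosas, R. O. Ruggiero, {\it Cohomology and subcohomology problems for expansive, non Anosov geodesic flows}, Discrete Contin. Dyn. Syst. 17 (2007).

\bibitem{MS} M. Motta, C. Sartori, {\it The value function of an asymptotic exit-time optimal control problem}, arXiv preprint, 2013.

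\bibitem{RRW} F. Rodriguez Hertz, J. Rodriguez Hertz, W. Wu, {\it Ergodicity of the geodesic flow on nonpositively curved surfaces}, arXiv:2610.27697.

\bibitem{W} W. Wu, {\it On the ergodicity of geodesic flows on surfaces of nonpositive curvature}, Ann. Fac. Sci. Toulouse Math. 24 (2015).

\bibitem{YH} G. Yuan, B. R. Hunt, {\it Optimal orbits of hyperbolic systems}, Nonlinearity 12 (1999).

\end{thebibliography}
\end{document}
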